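# A splitting method for the Landau–Coulomb equation: Convergence of the Takizuka–Abe and Nanbu algorithms

Claude

*Autonomous unpublished manuscript*

## Abstract

Binary collision algorithms are the standard Monte Carlo solvers for Coulomb collisions in plasmas. We treat them as splitting methods for a singular particle system and prove that they converge to the solution of the spatially homogeneous Landau equation. The Coulomb kernel is not regularised, the time horizon is arbitrary, and the initial datum is smooth and rapidly decaying but need not be close to equilibrium. First, the time discretisation is shown to have order $1$ in total variation. Second, the particle error is bounded by an explicit negative power of the number of particles, with a constant that is polynomial in the inverse time step. Third, if the two-particle subequations are solved exactly, then entropy and Fisher information decrease for every time step, and the convergence is uniform in time. The first two results are also established for the algorithms of Takizuka and Abe and of Nanbu in their original form.

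**Keywords.** Landau equation, Coulomb collisions, Splitting methods, Binary collision algorithms, Fisher information, Propagation of chaos

**AMS subject classifications.** 60H35, 65C35, 65M75, 82C40, 82D10

## 1 Introduction

This article concerns the stochastic approximation of the spatially homogeneous Landau equation with Coulomb interaction,

$$
\partial_t f=Q(f,f):=\nabla_v\cdot\int_{\mathbb R^3}a(v-w)(\nabla_v-\nabla_w)\big[f(v)f(w)\big]\,dw,\qquad a(z)=\frac1{|z|}\Big(\mathbb I_3-\frac{zz^\top}{|z|^2}\Big). \tag{1}
$$

Here $f(t,\cdot)$ is the velocity density of a plasma, with $f(0)=f_0$. In particle codes, (1) is usually solved by the algorithm of Takizuka and Abe [22] or that of Nanbu [19]. In each time step $\Delta$, the $N$ particles are matched at random, and the relative velocity of each pair is rotated by a random angle. The open problem addressed here is whether these algorithms converge to the solution of (1), and at which rate. A solution has to deal with three issues.

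- *The coefficients are singular.* Two particles with relative velocity $z$ scatter at a rate proportional to $|z|^{-3}$, so no time step is small for all pairs. Bobylev and Nanbu [2] derived the algorithms formally from (1), and numerical comparisons can be found in [25]. Bobylev and Potapenko [3] proved that the collision operator is approximated with order at least $1/2$. This is a consistency result, and a stability estimate is needed to turn it into an error bound. The error analysis of the related random collision system in [9] requires a regularised kernel.

- *The number of particles is finite.* For particle systems in continuous time, convergence rates are known for Maxwell molecules, hard potentials and moderately soft potentials [5, 12, 13]. In the Coulomb case, convergence was proved by Feng and Wang [11] and by Tabary [21], without a rate and without time discretisation.

- *The structure of the equation should be kept.* Equation (1) conserves momentum and energy and dissipates entropy. Guillen and Silvestre [16] discovered that it also dissipates Fisher information, and deduced that smooth solutions are global. Du, Li, Xie and Yu [10] obtained a conservative, entropy dissipating method by simulating each collision as a spherical Brownian motion.

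Our starting point is the approach of Buckwar, Samson, Tamborrino and Tubikanec [4] to SDEs with locally Lipschitz drift. They split the equation into exactly solvable parts instead of taming the drift. Each exact flow inherits the a priori bounds of its subequation, whatever the time step, and these bounds together with consistency give convergence. We carry this approach over to (1). The exactly solvable parts are now two-particle collisions, and Fisher information takes over the role of the moments.

In Lemma 2, we show that the local error is of order $\Delta^2$ in spite of the singularity. In Lemma 3, we prove stability in total variation around a smooth solution. Together they give convergence of order $1$ in the limit $N=\infty$ (Theorem 1). In Theorem 2, we show that the splitting method preserves the Lyapunov structure of (1). This leads, in Theorem 3 and Corollary 1, to the bound

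$$
\mathbb E\Big[\max_{n\Delta\le T}\|\rho_n-f(n\Delta)\|_{L^1}\Big]\le C\big(\Delta+N^{-1/13}\Delta^{-q}\big), \tag{2}
$$

where $\rho_n$ is a kernel density estimate built from the particles. We obtain $q=1$ for exact collisions, and $q=4$ for the Takizuka–Abe and Nanbu algorithms. For exact collisions, Theorem 4 extends the convergence to the whole half line. The algorithms themselves are not new. To our knowledge, however, (2) is their first convergence proof for the Coulomb kernel, and the first algebraic error bound for a particle approximation of (1).

Section 2 describes the model, and Section 3 the splitting method. Section 4 treats the time discretisation, Section 5 the preservation of structure, and Section 6 the particle error. The two classical algorithms are the subject of Section 7, and Section 8 concludes.

## 2 Model and properties

**Notation 1.** We write $\|\cdot\|$ for the total variation norm of a signed measure, which is the $L^1$ norm for densities, and $W_p$ for the Wasserstein distances. On the unit sphere $\mathbb S^2$, the gradient is $\nabla_\sigma$, the Laplace–Beltrami operator is $\mathsf L$, and the $L^1$ norm is $\|\cdot\|_{\mathbb S}$. For $g:\mathbb R^3\to\mathbb R$, we set
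$$
[g]:=\max_{0\le k\le6}\ \sup_{v}\,(1+|v|)^6\,|\nabla^kg(v)|.
$$
A pair of velocities $(v,w)$ is described by $c=(v+w)/2$ and $z=v-w=r\sigma$, where $r=|z|$. Note that $dv\,dw=dc\,dz$.

**Assumption 1.** The function $f$ is a classical solution of (1) on $[0,T]$, each $f(t)$ is a probability density, and $\sup_{t\le T}[f(t)]<\infty$.

If $f_0$ is bounded by a Maxwellian, then the solution is global and belongs to the Schwartz class for $t>0$ [16]. Combined with the local theory in weighted Sobolev spaces [18], this yields Assumption 1 for every $T$ when $f_0$ is also a Schwartz function.

Throughout, $C$ may depend on $T$, on the bound in Assumption 1, and on the fixed kernels $p$ and $\chi$ introduced below. It does not depend on $\Delta$, $N$ or $n$.

### 2.1 Noise structure: pair interactions

In the variables $(c,r,\sigma)$, we have
$$
\mathcal L:=(\nabla_v-\nabla_w)\cdot a(v-w)(\nabla_v-\nabla_w)=\frac4{r^3}\,\mathsf L,\qquad Q(g,g)=\int\mathcal L(g\otimes g)\,dw. \tag{3}
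$$
The Kac-type particle system associated with (1) is the degenerate diffusion on $\mathbb R^{3N}$ with generator
$$
\frac1{N-1}\sum_{i<j}\mathcal L_{ij}, \tag{4}
$$
where $\mathcal L_{ij}$ acts as $\mathcal L$ on the velocities $i$ and $j$. We also use the non-divergence form $Q(g,g)=(a*g):\nabla^2g+8\pi g^2$.

### 2.2 Lyapunov structure: entropy and Fisher information

Let $\mathcal M$ be the Maxwellian with the same mean and energy as $f_0$. For a probability density $F$ on $\mathbb R^{3N}$, let
$$
H(F)=\int F\log\frac F{\mathcal M^{\otimes N}},\qquad I(F)=\int\frac{|\nabla F|^2}F .
$$
The functional $I$ is convex and lower semicontinuous in $L^1$, and it does not increase under convolution with a probability density. The same is true of its part
$$
I_e(F)=\int\frac{|\nabla_{v_i}F|^2+|\nabla_{v_j}F|^2}F=\int\frac{\frac12|\nabla_cF|^2+2(\partial_rF)^2+2r^{-2}|\nabla_\sigma F|^2}{F} \tag{5}
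$$
belonging to a pair $e=\{i,j\}$.

Assumption 1 implies that $f_0$ has finite energy and finite Fisher information. Indeed, Taylor's formula and $f_0\ge0$ give $|\nabla f_0(v)|^2\le2f_0(v)\sup_{B(v,1)}(|\nabla f_0|+|\nabla^2f_0|)$.

For positive $\psi$ on $\mathbb S^2$, write $i(\psi)=\int|\nabla_\sigma\psi|^2/\psi\,d\sigma$. We need the following inequality of Guillen and Silvestre [16]. If $\psi$ is smooth, positive and even, then
$$
\frac d{d\tau}\,i(e^{\tau\mathsf L}\psi)\le-\frac{19}2\,i(e^{\tau\mathsf L}\psi). \tag{6}
$$

## 3 Splitting method

Let $N\ge4$ be even, $\Delta\in(0,1]$ and $t_n=n\Delta$.

**Step (i): Choice of the subequations.** A given pair belongs to a uniformly chosen perfect matching $\pi$ of $\{1,\dots,N\}$ with probability $1/(N-1)$. Hence (4) is the average over $\pi$ of the generators $\sum_{e\in\pi}\mathcal L_e$. Each of these describes $N/2$ independent two-particle systems.

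**Step (ii): Exact solution of the subequations.** By (3), a two-particle system keeps $c$ and $r$ fixed, while $\sigma$ performs a Brownian motion on $\mathbb S^2$. After time $\Delta$, the velocities are
$$
v'=c+\tfrac r2\sigma',\qquad w'=c-\tfrac r2\sigma'. \tag{7}
$$
The direction $\sigma'$ makes a random angle $\theta$ with $\sigma$ and has uniform azimuth. The variable $\zeta=\sin^2(\theta/2)$ has a density $p_\tau$ on $(0,1)$, where
$$
\tau=4\Delta/r^3 .
$$
The density $p_\tau$ is $4\pi$ times the heat kernel of $e^{\tau\mathsf L}$, and we call it the *exact kernel* (cf. [2, 10]). If $r=0$, the velocities are left unchanged.

To cover the algorithms in Section 7, we allow other families of densities in (7).

**Assumption 2.** The density $p_\tau(\zeta)$ is twice continuously differentiable in $\tau>0$, and the following conditions hold.

- (K1) The function $m(\tau)/\tau$, where $m(\tau)=\int_0^1\zeta p_\tau\,d\zeta$, extends to a $C^1$ function on $[0,1]$ with value $1$ at $0$.
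- (K2) For $\tau\le1$, $k\in\{1,2\}$ and $j\in\{0,1,2\}$, we have $\int_0^1\zeta^k|\partial_\tau^jp_\tau|\,d\zeta\le C\tau^{k-j}$.
- (K3) For all $\tau>0$, we have $\int_0^1|\tau\partial_\tau p_\tau|\,d\zeta\le C$.

The exact kernel satisfies Assumption 2, see Proposition 1.

**Step (iii): Composition of the solutions.** Let $V_0^1,\dots,V_0^N$ be independent with density $f_0$. Given $V_n$, draw a uniform perfect matching and apply (7) independently to its pairs. This defines $V_{n+1}$. We denote by $F_n$ the density of $V_n$, which is symmetric, and by $\mu_n=N^{-1}\sum_i\delta_{V_n^i}$ the empirical measure.

Let $M(g,h)$ be the law of $v'$ when $(v,w)$ has law $g\otimes h$. The map $M$ extends bilinearly to signed measures, commutes with joint translations, and satisfies
$$
\|M(g,h)\|\le\|g\|\,\|h\|. \tag{8}
$$
The version of the method with infinitely many particles is
$$
\tilde f_{n+1}=M(\tilde f_n,\tilde f_n),\qquad\tilde f_0=f_0 .
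$$

## 4 Convergence in total variation

Assumption 2 is in force throughout this section.

### 4.1 Required background

Let $S_\theta$ be the operator on $\mathbb S^2$ that averages over circles of geodesic radius $\theta$, and let $K_\tau=\int_0^1p_\tau(\zeta)S_\theta\,d\zeta$. Both are self-adjoint Markov operators that commute with orthogonal maps. A collision acts on a two-particle density by applying $K_\tau$ in the variable $\sigma$.

**Lemma 1 (Circular means).** *For smooth $\psi$, all $\theta\in[0,\pi]$ and all $\tau>0$,*
$$
\|S_\theta\psi-\psi\|_{\mathbb S}\le C\zeta\|\mathsf L\psi\|_{\mathbb S},\qquad
\|K_\tau\psi-\psi-\tau\mathsf L\psi\|_{\mathbb S}\le C\tau^2\big(\|\mathsf L\psi\|_{\mathbb S}+\|\mathsf L^2\psi\|_{\mathbb S}\big).
$$

*Proof.* The divergence theorem on a spherical cap gives
$$
\partial_\theta S_\theta\psi=\frac1{\sin\theta}\int_0^\theta S_\vartheta\mathsf L\psi\,\sin\vartheta\,d\vartheta .
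$$
Let $\zeta\le1/2$. Since $\int_0^\theta\tan(\vartheta/2)\,d\vartheta=-\log(1-\zeta)=\zeta+O(\zeta^2)$, integration yields the first bound. Applying that bound to $S_\vartheta\mathsf L\psi$ inside the integral yields
$$
\|S_\theta\psi-\psi-\zeta\mathsf L\psi\|_{\mathbb S}\le C\zeta^2\big(\|\mathsf L\psi\|_{\mathbb S}+\|\mathsf L^2\psi\|_{\mathbb S}\big).
$$
For $\zeta>1/2$, both estimates follow from $\|\psi-\bar\psi\|_{\mathbb S}\le C\|\mathsf L\psi\|_{\mathbb S}$, where $\bar\psi$ is the mean of $\psi$. This inequality holds because the Green function of the sphere is integrable.

If $\tau\le1$, we integrate the last display against $p_\tau$ and use (K1) and (K2). If $\tau>1$, the second claim follows from the first. ∎

### 4.2 Convergence of the splitting method

The factor $\tau^2$ in Lemma 1 is of size $\Delta^2r^{-6}$, which is not locally integrable in $z$. The next proof gains a factor $r^2$ twice from the symmetry of a collision.

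**Lemma 2 (Consistency).** *For every probability density $g$ with $[g]<\infty$,*
$$
\|M(g,g)-g-\Delta Q(g,g)\|\le C[g]^2\Delta^2 .
$$

*Proof.* Let $G(c,z)=g(c+z/2)\,g(c-z/2)$ and $R=K_\tau G-G-\tau\mathsf LG$. By (3), the function to be estimated is
$$
d(v)=\int R(v-z/2,z)\,dz .
$$
Since $G$ is even in $z$, so is $R$. Moreover, $R(c,\cdot)$ has mean zero on every sphere centred at the origin. Therefore
$$
d(v)=\int\Big[\tfrac12R(v-z/2,z)+\tfrac12R(v+z/2,z)-R(v,z)\Big]dz,
$$
and consequently
$$
\|d\|\le C\iint_{r\le1}r^2|\nabla_c^2R|\,dc\,dz+2\iint_{r>1}|R|\,dc\,dz .
$$
For $j=1,2$ and any smooth $\Phi$, we have $|\mathsf L^j\Phi|\le C\sum_{k=1}^4r^k|\nabla_z^k\Phi|$.

Consider $r\le1$ and $\Phi=\nabla_c^2G$. As $\Phi$ is even in $z$, its gradient in $z$ vanishes at $z=0$. Thus $|\mathsf L^j\Phi|\le C[g]^2r^2(1+|c|)^{-12}$. The derivative $\nabla_c$ commutes with $K_\tau$ and $\mathsf L$, so Lemma 1 bounds the first integral by
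$$
C[g]^2\int_0^1r^2\cdot\frac{\Delta^2}{r^6}\cdot r^2\cdot r^2\,dr=C[g]^2\Delta^2 .
$$
By Lemma 1 again, the second integral is at most
$$
C\Delta^2\iint_{r>1}r^{-2}\sum_{k=1}^4|\nabla_z^kG|\,dc\,dz\le C[g]^2\Delta^2. \qquad∎
$$

We turn to stability. As in the work of Desvillettes and Mouhot [8] on the Boltzmann equation, all derivatives are placed on one smooth solution. The radial computation below is related to the cancellation lemma of [1].

**Lemma 3 (Stability).** *Let $g$ be a probability density with $[g]<\infty$. Then*
$$
\sup_{w}\|M(g,\delta_w)-g\|\le C[g]\Delta. \tag{9}
$$
*Consequently, every probability measure $\nu$ satisfies*
$$
\|M(\nu,\nu)-M(g,g)\|\le(1+C[g]\Delta)\,\|\nu-g\|. \tag{10}
$$

*Proof.* Fix $w$, and put $s=r^3$ and $G(s,\sigma)=g(w+s^{1/3}\sigma)$, so that $dv=\frac13ds\,d\sigma$. By (7), $v'-w=r(\sigma+\sigma')/2$. This vector has length $r\sqrt{1-\zeta}$, makes the angle $\theta/2$ with $\sigma$, and has uniform azimuth. Hence $M(g,\delta_w)$ is the image of the density
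$$
\tfrac13\,p_{4\Delta/s}(\zeta)\,S_{\theta/2}G(s,\sigma)
$$
under the map $(s,\zeta,\sigma)\mapsto w+s^{1/3}\sqrt{1-\zeta}\,\sigma$.

*Angular part.* We have $m(\tau)\le C\tau$ for all $\tau>0$. By Lemma 1, replacing $S_{\theta/2}G$ by $G$ changes the above density in $L^1$ by at most
$$
C\Delta\int\frac{|\mathsf LG|}{r^3}\,dv\le C\Delta\int\Big(\frac{|\nabla g|}{r^2}+\frac{|\nabla^2g|}r\Big)dv\le C[g]\Delta .
$$

*Radial part.* After this replacement, each ray evolves separately under the Markov transition
$$
s\mapsto s(1-\zeta)^{3/2},\qquad\zeta\sim p_{4\Delta/s}.
$$
Let $\mathcal R$ be its action on densities on $(0,\infty)$. We claim that
$$
\int_0^\infty(\mathcal R1-1)_+\,ds\le C\Delta. \tag{11}
$$
Assume this for the moment, and let $1_x$ be the indicator of $(0,x)$. The function $\mathcal R1_x$ has mass $x$, is supported in $(0,x)$, and is bounded by $\mathcal R1$. Hence
$$
\|\mathcal R1_x-1_x\|=2\|(\mathcal R1_x-1_x)_+\|\le C\Delta .
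$$
Writing $G(\cdot,\sigma)=-\int_0^\infty\partial_sG(x,\sigma)\,1_x\,dx$, we obtain
$$
\iint|\mathcal RG-G|\,ds\,d\sigma\le C\Delta\iint|\partial_sG|\,ds\,d\sigma\le C\Delta\int\frac{|\nabla g|}{r^2}\,dv\le C[g]\Delta .
$$
This proves (9).

*Proof of (11).* After rescaling $s$ by $4\Delta$, we may take $\tau=1/s$ and only have to show that the integral is finite. Define
$$
u=-\tfrac32\log(1-\zeta),\qquad T_uh(s)=e^uh(e^us),\qquad Dh=(sh)' .
$$
The maps $T_u$ are isometries of $L^1(0,\infty)$, and $\mathcal R1=\int_0^1T_u\big(p_{1/s}(\zeta)\big)\,d\zeta$.

Choose a smooth $\eta:(0,\infty)\to[0,1]$ that vanishes on $(0,1]$ and equals $1$ on $[2,\infty)$. Set $h_\zeta(s)=\eta(s)p_{1/s}(\zeta)$. The contribution of $1-\eta$ to $\mathcal R1$ has mass at most $2$. By (K2), the contribution of $h_\zeta$ with $\zeta>1/2$ has mass at most $C\int_1^\infty s^{-2}ds$. For $\zeta\le1/2$, we expand
$$
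T_uh_\zeta=h_\zeta+uDh_\zeta+\int_0^u(u-u')\,T_{u'}D^2h_\zeta\,du' \tag{12}
$$
and integrate over $\zeta$.

The first term in (12) contributes a function bounded by $1$. Since $s\partial_s=-\tau\partial_\tau$, (K2) gives
$$
\int_0^1\zeta^2|D^jh_\zeta(s)|\,d\zeta\le Cs^{-2}1_{\{s\ge1\}},\qquad j=1,2 .
$$
As $u\le C\zeta$, the last term in (12) therefore contributes an integrable function. Finally, $u1_{\{\zeta\le1/2\}}=\frac32\zeta+O(\zeta^2)$ on $(0,1)$. Up to an integrable function, the middle term thus contributes
$$
\tfrac32\int_0^1\zeta Dh_\zeta\,d\zeta=\tfrac32\big(\eta(s)\,s\,m(1/s)\big)',
$$
and this is integrable by (K1). Hence $\mathcal R1$ is at most $1$ plus an integrable function, which is (11).

*Proof of (10).* The measure $h=\nu-g$ has total mass zero, so
$$
M(\nu,\nu)-M(g,g)=M(h,\nu)+\int\big(M(g,\delta_w)-g\big)\,h(dw).
$$
We apply (8) to the first term and (9) to the second. ∎

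**Theorem 1 (Convergence of order 1).** *Let Assumptions 1 and 2 hold. Every sequence $(\nu_n)$ of probability measures satisfies*
$$
\max_{t_n\le T}\|\nu_n-f(t_n)\|\le C\Big(\Delta+\|\nu_0-f_0\|+\sum_{t_{n+1}\le T}\|\nu_{n+1}-M(\nu_n,\nu_n)\|\Big). \tag{13}
$$
*In particular, $\max_{t_n\le T}\|\tilde f_n-f(t_n)\|\le C\Delta$.*

*Proof.* The non-divergence form of $Q$ and Assumption 1 give $|\nabla^k\partial_tf|\le C(1+|v|)^{-6}$ for $k\le2$. Using that form once more, we see that $t\mapsto Q(f(t),f(t))$ is Lipschitz in $L^1$. Together with Lemma 2, this yields
$$
\|f(t_{n+1})-M(f(t_n),f(t_n))\|\le C\Delta^2 .
$$
By (10), the errors $e_n=\|\nu_n-f(t_n)\|$ then satisfy
$$
e_{n+1}\le(1+C\Delta)e_n+C\Delta^2+\|\nu_{n+1}-M(\nu_n,\nu_n)\| .
$$
Iterating this inequality proves (13). ∎

## 5 Structure preservation

Theorem 1 cannot be applied to the empirical measures themselves, because they are singular with respect to $f$. We shall smooth them, and the resulting error will be controlled by the Fisher information of $F_n$.

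Let $P_e$ denote the action on densities of a collision of the pair $e$. The computation in the next proof is that of [16]. Its use for $N$ particles in continuous time goes back to [7, 14, 21].

**Lemma 4 (Fisher information in one collision).** *Let $I(F)<\infty$. For any kernel and disjoint pairs $e,e'$, we have $I_{e'}(P_eF)\le I_{e'}(F)$. For the exact kernel, we also have $I_e(P_eF)\le I_e(F)$, provided that $F$ is invariant under exchanging the two velocities in $e$.*

*Proof.* By Gaussian convolution and lower semicontinuity, we may assume that $F$ is smooth, positive and bounded. Then $P_eF$ is bounded, and it is $C^1$ outside $\{z=0\}$. This set has codimension $3$, so it is removable for $\sqrt{P_eF}\in H^1$.

If a first-order derivative $\partial$ commutes with $P_e$, the Cauchy–Schwarz inequality gives $(\partial P_eF)^2\le P_eF\cdot P_e\big((\partial F)^2/F\big)$. Hence
$$
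\int_{\mathbb S^2}\frac{(\partial P_eF)^2}{P_eF}\,d\sigma\le\int_{\mathbb S^2}\frac{(\partial F)^2}F\,d\sigma. \tag{14}
$$
This applies to the velocities outside $e$, which proves the first claim. It also applies to $c$.

It remains to treat $r$ and $\sigma$ in (5) for the exact kernel. Let $F$ evolve by $\partial_tF=\alpha\mathsf LF$ with $\alpha=4r^{-3}$, and put $\ell=\log F$. On each sphere,
$$
\frac d{dt}\int\frac{(\partial_rF)^2}F\,d\sigma=-2\alpha\int F|\nabla_\sigma\partial_r\ell|^2d\sigma-2\alpha'\int F\,\nabla_\sigma\partial_r\ell\cdot\nabla_\sigma\ell\,d\sigma\le\frac{\alpha'^2}{2\alpha}\,i(F)=\frac{9\alpha}{2r^2}\,i(F).
$$
By the exchange symmetry, $F$ is even in $\sigma$. Thus (6) gives
$$
\frac d{dt}\,r^{-2}i(F)\le-\frac{19\alpha}{2r^2}\,i(F).
$$
The sum of the two derivatives is nonpositive. Integration over $t\in[0,\Delta]$ and over the remaining variables proves the second claim. ∎

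**Theorem 2 (Discrete Lyapunov structure).** *For all $\Delta$ and $N$, the following statements hold.*

1. *The sums $\sum_iV_n^i$ and $\sum_i|V_n^i|^2$ do not depend on $n$.*
2. *$H(F_{n+1})\le H(F_n)$.*
3. *For the exact kernel, $I(F_{n+1})\le I(F_n)\le NI(f_0)$.*

*Proof.* The first statement is clear from (7). The density $\mathcal M^{\otimes N}$ is constant on the spheres on which the collisions act, so it is invariant. The second statement follows because Markov kernels contract relative entropy. (These two properties are well known, cf. [10].)

For the third, fix a matching $\pi$ and apply its collisions one after another to $F_n$. Each collision preserves the exchange symmetry of the other pairs in $\pi$. Since $I=\sum_{e\in\pi}I_e$, Lemma 4 shows that $I$ does not increase. Averaging over $\pi$ and using convexity completes the proof. ∎

## 6 Convergence of the particle approximation

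Fix an even, smooth probability density $\chi$ supported in the unit ball, and write $\chi_b=b^{-3}\chi(\cdot/b)$. We set
$$
\varepsilon=N^{-1/13},\qquad b=\varepsilon^2,\qquad\rho_n=\mu_n*\chi_b .
$$
The smoothing is applied to the output only and does not enter the algorithm.

### 6.1 Bounded time intervals

Let Assumptions 1 and 2 hold, and let $B\ge1$ be such that
$$
I(F_n)\le NB^2\qquad\text{for all }t_n\le T. \tag{15}
$$
The following lemma is a quantitative counterpart of the results of Hauray and Mischler [17] on the Fisher information of limits of empirical measures.

**Lemma 5 (Regularity of the density estimate).** *For $t_n\le T$, we have $\mathbb E\|\nabla\rho_n\|\le CB$.*

*Proof.* We drop the index $n$. Let $\lambda=b^{3/2}$ and $\psi=\nabla\rho/(|\nabla\rho|^2+\lambda^2)^{1/2}$. Then
$$
|\nabla\rho|\le\psi\cdot\nabla\rho+\min\{\lambda,|\nabla\rho|\}.
$$
Since $\nabla\rho(v)=-N^{-1}\sum_i\nabla_{V^i}\chi_b(v-V^i)$, integration by parts against $F$ gives
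$$
\mathbb E[\psi\cdot\nabla\rho](v)=\frac1N\sum_i\mathbb E\Big[\chi_b(v-V^i)\big(\psi\cdot\nabla_i\log F+\operatorname{div}_{V^i}\psi\big)\Big].
$$
Here $|\psi|\le1$ and $|\operatorname{div}_{V^i}\psi|\le C/(N\lambda b^5)=C$, because $Nb^{13/2}=1$. By (15), the integral of the last display over $v$ is at most $B+C$.

Now let $\Lambda=2b^{-1/2}$. Conservation of energy and Markov's inequality yield
$$
\mathbb E\int\min\{\lambda,|\nabla\rho|\}\,dv\le C\lambda\Lambda^3+\frac Cb\,\mathbb P(|V^1|>\Lambda-1)\le C. \qquad∎
$$

**Lemma 6 (Local particle error).** *We have $\mathbb E\|\rho_0-f_0\|\le C\varepsilon$ and, for $t_{n+1}\le T$,*
$$
\mathbb E\|\rho_{n+1}-M(\rho_n,\rho_n)\|\le CB\varepsilon .
$$

*Proof.* Let $\tilde\chi=\chi_b*\chi_\varepsilon$. This function is supported in $B(0,2\varepsilon)$ and satisfies $\tilde\chi\le C\varepsilon^{-3}$ and $\|\nabla\tilde\chi\|\le C/\varepsilon$. We pass from $\rho_{n+1}$ to $M(\rho_n,\rho_n)$ through the densities
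$$
\mu_{n+1}*\tilde\chi,\qquad M(\mu_n,\mu_n)*\tilde\chi,\qquad M(\rho_n,\rho_n)*\tilde\chi .
$$

*First and last difference.* We have $\|\rho_{n+1}-\mu_{n+1}*\tilde\chi\|\le\varepsilon\|\nabla\rho_{n+1}\|$. Since $M$ commutes with joint translations, (8) gives
$$
\|M(\rho_n,\rho_n)*\tilde\chi-M(\rho_n,\rho_n)\|\le4\varepsilon\|\nabla\rho_n\| .
$$
By Lemma 5, both terms have expectation at most $CB\varepsilon$.

*Second difference.* We condition on $V_n$. The conditional mean of $\mu_{n+1}$ is
$$
\bar\mu=\frac1{N(N-1)}\sum_{i\ne j}M(\delta_{V_n^i},\delta_{V_n^j}),
$$
and $\|\bar\mu-M(\mu_n,\mu_n)\|\le2/N$.

Assign to every pair $e$ an independent collision outcome, independently of $\pi$. Then $\mu_{n+1}*\tilde\chi(v)=\sum_{e\in\pi}X_e$, where $0\le X_e\le\kappa:=C/(N\varepsilon^3)$. The mean of this sum is $y(v)=\bar\mu*\tilde\chi(v)\le N\kappa/2$. Two disjoint pairs both belong to $\pi$ with probability $1/((N-1)(N-3))$, and two distinct overlapping pairs never do. The variance of the sum is therefore at most
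$$
\kappa y+\frac{2y^2}{N-3}\le5\kappa y .
$$
We use this bound for $|v|\le\Lambda:=\varepsilon^{-1/2}$, and the energy for $|v|>\Lambda$. The Cauchy–Schwarz inequality then gives
$$
\mathbb E\|\mu_{n+1}*\tilde\chi-\bar\mu*\tilde\chi\|\le C(\kappa\Lambda^3)^{1/2}+C\Lambda^{-2}\le C\varepsilon .
$$
The same estimate for independent particles, with $\kappa=C/(Nb^3)=C\varepsilon^7$, gives $\mathbb E\|\rho_0-f_0*\chi_b\|\le C\varepsilon$. As $\|f_0*\chi_b-f_0\|\le Cb$, the first claim of the lemma follows.

*Third difference.* We show that, uniformly in $\Delta$,
$$
W_1\big(M(\delta_v,\delta_w),M(\delta_{\hat v},\delta_{\hat w})\big)\le C\big(|v-\hat v|+|w-\hat w|\big). \tag{16}
$$
We may assume $0<r\le\hat r$, the case $r=0$ being obvious. We change the parameters in (7) one at a time.

- Replacing $\tau$ by $\hat\tau$ on the sphere of diameter $r$ costs at most $Cr\log(\hat r/r)\le C(\hat r-r)$, by (K3).
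- Rotating $\sigma$ to $\hat\sigma$ costs at most $r|\sigma-\hat\sigma|\le|z-\hat z|$.
- Changing the diameter and the centre costs at most $(\hat r-r)+|c-\hat c|$.

This proves (16). Since $W_1(\mu_n,\rho_n)\le b$, the third difference has norm at most $C\|\nabla\tilde\chi\|\,b\le C\varepsilon$. ∎

**Theorem 3 (Convergence of the particle method).** *Under Assumptions 1 and 2 and the bound (15),*
$$
\mathbb E\Big[\max_{t_n\le T}\|\rho_n-f(t_n)\|\Big]\le C\Big(\Delta+\frac{BN^{-1/13}}\Delta\Big).
$$
*For the exact kernel, (2) holds with $q=1$. In particular, the choice $\Delta=N^{-1/26}$ gives an error of at most $CN^{-1/26}$.*

*Proof.* Apply (13) pathwise with $\nu_n=\rho_n$, take expectations, and use Lemma 6. For the exact kernel, Theorem 2 allows $B^2=\max\{1,I(f_0)\}$. ∎

### 6.2 Long-time behaviour

Solutions of (1) with rapidly decaying data converge to $\mathcal M$ [6]. The discrete Lyapunov structure transfers this behaviour to the particles.

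**Theorem 4 (Convergence uniformly in time).** *Let Assumption 1 hold for every $T$, and suppose that $W_2(f(t),\mathcal M)\to0$ as $t\to\infty$. Consider the exact kernel, and let $\Delta\to0$ and $\Delta N^{1/13}\to\infty$. Then*
$$
\sup_{n\ge0}\mathbb E\big[W_2(\mu_n,f(t_n))^2\big]\to0 .
$$

*Proof.* First fix $T$ and let $t_n\le T$. We have $W_2(\mu_n,\rho_n)\le b$. By [24, Theorem 6.15] and Assumption 1, for every $\Lambda\ge1$,
$$
\tfrac12W_2(\rho_n,f(t_n))^2\le\int|v|^2|\rho_n-f(t_n)|\,dv\le2\Lambda^2\|\rho_n-f(t_n)\|+\frac C\Lambda+\Big|\int|v|^2(\rho_n-f_0)\,dv\Big| .
$$
Energy is conserved, so the last term does not depend on $n$. It tends to zero in mean by the law of large numbers. Theorem 3 therefore gives the claim on $[0,T]$.

Next, let $\omega_N^2$ be the mean squared $W_2$ distance between $\mathcal M$ and the empirical measure of $N$ independent samples from it. Then $\omega_N\to0$. For symmetric laws,
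$$
\Big|N^{-1/2}W_2(F_n,\mathcal M^{\otimes N})-\big(\mathbb E\,W_2(\mu_n,\mathcal M)^2\big)^{1/2}\Big|\le\omega_N. \tag{17}
$$
Indeed, a coupling of two configurations couples their empirical measures. Conversely, one can match two independent configurations optimally and then relabel both by the same uniform permutation (cf. [17]).

Given $\delta\in(0,1)$, choose $T\ge1$ such that $W_2(f(t),\mathcal M)\le\delta$ for $t\ge T-1$, and let $n_0=\lfloor T/\Delta\rfloor$. By the first part and (17), $W_2(F_{n_0},\mathcal M^{\otimes N})\le(\delta+o(1))\sqrt N$.

In the rest of the proof, $C_0$ depends on $f_0$ only. By Theorem 2, the Fisher information of $F_{n_0}$ relative to $\mathcal M^{\otimes N}$ is at most $C_0N$. The HWI inequality [20] bounds $H$ by $W_2$ times the square root of this quantity, so
$$
H(F_{n_0})\le C_0N(\delta+o(1)).
$$
By Theorem 2, the same bound holds for all $n\ge n_0$. Talagrand's inequality $W_2(F,\mathcal M^{\otimes N})^2\le C_0H(F)$ [23] and (17) now give
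$$
\sup_{n\ge n_0}\mathbb E\,W_2(\mu_n,\mathcal M)^2\le C_0\delta+o(1).
$$
Since $W_2(f(t_n),\mathcal M)\le\delta$ for $n\ge n_0$ and $\delta$ is arbitrary, the theorem follows. ∎

## 7 The Takizuka–Abe and Nanbu algorithms

The classical algorithms replace the exact kernel by laws that are easier to sample. In the units of (1), they read as follows.

- *Takizuka–Abe* [22]: $\tan(\theta/2)=\sqrt\tau\,|\xi|$, where $\xi$ is standard normal.
- *Nanbu* [19]: $\sigma'$ has density proportional to $e^{A\cos\theta}$, where $A=A(\tau)$ solves $\coth A-1/A=e^{-2\tau}$.

**Proposition 1.** *The exact kernel, the Takizuka–Abe kernel and the Nanbu kernel satisfy Assumption 2.*

*Proof.* See Appendix A. ∎

For the two approximate kernels, we do not know whether Fisher information decreases. However, a polynomial bound is all that Theorem 3 requires.

**Proposition 2.** *For the Takizuka–Abe and Nanbu kernels, $I(F_n)\le CN\Delta^{-6}$ whenever $t_n\le T$.*

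*Proof.* See Appendix B. ∎

**Corollary 1.** *Under Assumption 1, the Takizuka–Abe and Nanbu algorithms satisfy*
$$
\max_{t_n\le T}\|\tilde f_n-f(t_n)\|\le C\Delta,\qquad
\mathbb E\Big[\max_{t_n\le T}\|\rho_n-f(t_n)\|\Big]\le C\big(\Delta+N^{-1/13}\Delta^{-4}\big).
$$

*Proof.* Combine Propositions 1 and 2 with Theorem 1 and with Theorem 3 for $B=C\Delta^{-3}$. ∎

## 8 Conclusion and discussion

Binary collision algorithms converge to smooth solutions of the Landau–Coulomb equation without any truncation of the interaction. Their time discretisation has order $1$ in total variation, which improves on the consistency order $1/2$ in [3]. A prescribed accuracy is reached at a cost polynomial in its inverse.

The splitting structure enters in two places. First, a collision is a Markov operator for every step size. It therefore absorbs the rough part of the error in Lemma 3, and no regularity of the numerical solution is needed there. Second, the exact two-particle flows dissipate Fisher information, which supplies the regularity needed to pass to finitely many particles.

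The results have several limitations. The exponents $1/13$ and $q$ are not optimised, and they are far too weak to guide the choice of $N$ in practice. The bound (2) deteriorates as $\Delta\to0$ with $N$ fixed, so it gives no rate for the continuous-time system (4). Convergence uniformly in time is proved only for the exact kernel, and without a rate. Finally, plasmas with several species or with spatial dependence are not covered.

## Appendix A: Proof of Proposition 1

**Exact kernel.** Since $\mathbb E\cos\theta=e^{-2\tau}$, we have $m(\tau)=(1-e^{-2\tau})/2$, which gives (K1). The Gaussian bounds for time derivatives of the heat kernel [15] state that
$$
|\partial_\tau^jp_\tau(\zeta)|\le C\tau^{-1-j}e^{-\zeta/(C\tau)},\qquad\tau\le1,\ j\le2. \tag{18}
$$
They imply (K2), and (K3) for $\tau\le1$. For $\tau\ge1$, the expansion in spherical harmonics gives $|\partial_\tau p_\tau|\le Ce^{-2\tau}$.

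For the other two kernels, we use
$$
J(\tau):=\int_0^1\frac{(\tau\partial_\tau p_\tau)^2}{p_\tau}\,d\zeta .
$$
By the Cauchy–Schwarz inequality, (K3) holds as soon as $J$ is bounded.

**Takizuka–Abe kernel.** Here $\zeta=\tau\xi^2/(1+\tau\xi^2)$. Thus $m(\tau)/\tau=\mathbb E[\xi^2/(1+\tau\xi^2)]$, and (K1) holds.

The variable $\zeta$ is a fixed one-to-one function of $x=\sqrt\tau|\xi|$, and $\zeta\le x^2$. The density $n_\tau$ of $x$ satisfies
$$
|\partial_\tau^jn_\tau|\le C\tau^{-j}(1+x^2/\tau)^jn_\tau,
$$
which gives (K2). Moreover, $J\equiv\mathbb E(\xi^2-1)^2/4=1/2$.

**Nanbu kernel.** By construction, $m$ is the same as for the exact kernel, so (K1) holds. We have
$$
p_\tau(\zeta)=\frac{2Ae^{-2A\zeta}}{1-e^{-2A}} .
$$
Let $\phi(A)=\coth A-1/A$. The derivative $\phi'(A)$ is the variance of $\cos\theta$ and is comparable to $(1+A)^{-2}$. Furthermore, $|\phi''(A)|\le C(1+A)^{-3}$, and $1+A$ is comparable to $1+1/\tau$.

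Differentiating $\phi(A)=e^{-2\tau}$ gives $|\partial_\tau^jA|\le C\tau^{-1-j}$ for $\tau\le1$ and $j\le2$. Hence (18) holds for this kernel too, and (K2) follows. Finally, for all $\tau>0$,
$$
J(\tau)=(\tau\partial_\tau A)^2\phi'(A)=\frac{4\tau^2e^{-4\tau}}{\phi'(A)}\le C(1+\tau)^2e^{-4\tau}. \tag{19}
$$
In particular, $J$ is bounded. ∎

## Appendix B: Proof of Proposition 2

For smooth positive $\psi$ on $\mathbb S^2$, define
$$
\mathcal J_\tau(\psi)=\int\frac{(\tau\partial_\tau K_\tau\psi)^2}{K_\tau\psi}\,d\sigma .
$$
We first show that both kernels satisfy, with $\tau=4\Delta/r^3$,
$$
r^{-2}\mathcal J_\tau(\psi)\le C\Delta^2r^{-2}\,i(\psi)+C\Delta^{-10/3}\int\psi\,d\sigma. \tag{20}
$$
The Cauchy–Schwarz inequality in $\zeta$ gives $\mathcal J_\tau(\psi)\le J(\tau)\int\psi\,d\sigma$. For the Nanbu kernel, (19) yields
$$
r^{-2}J(\tau)=(4\Delta)^{-2/3}\tau^{2/3}J(\tau)\le C\Delta^{-2/3},
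$$
so (20) holds. For the Takizuka–Abe kernel, $J=1/2$ gives (20) when $r\ge\Delta^{5/3}$.

It remains to consider the Takizuka–Abe kernel for $r<\Delta^{5/3}$, in which case $\tau\ge\Delta^{-4}$. We write $K_\tau\psi=\mathbb E[S_\theta\psi]$ with $\theta=2\arctan(\sqrt\tau|\xi|)$. We have
$$
|\partial_\theta S_\theta\psi|^2\le\big(S_\theta|\nabla_\sigma\psi|\big)^2\le S_\theta\psi\cdot S_\theta\big(|\nabla_\sigma\psi|^2/\psi\big).
$$
The Cauchy–Schwarz inequality in $\xi$ therefore gives
$$
\mathcal J_\tau(\psi)\le\mathbb E\big[(\tau\partial_\tau\theta)^2\big]\,i(\psi)=\mathbb E\Big[\frac{\tau\xi^2}{(1+\tau\xi^2)^2}\Big]\,i(\psi)\le C\tau^{-1/2}\,i(\psi)\le C\Delta^2\,i(\psi).
$$
This completes the proof of (20).

Now consider one collision $P_e$. As in Lemma 4, we may take $F$ smooth, positive and bounded. Inequality (14) applies to the derivatives in $c$. It also applies to the three infinitesimal rotations of $z$, whose squares sum to $|\nabla_\sigma F|^2$. In the radial direction,
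$$
\partial_rP_eF=K_\tau\partial_rF-\frac3r\,(\tau\partial_\tau K_\tau)F .
$$
Using $(x+y)^2\le(1+\Delta)x^2+2y^2/\Delta$, and the argument of (14) for the first term, we obtain
$$
\int\frac{(\partial_rP_eF)^2}{P_eF}\,d\sigma\le(1+\Delta)\int\frac{(\partial_rF)^2}F\,d\sigma+\frac{18}{\Delta r^2}\,\mathcal J_\tau(F).
$$
By (5) and (20), it follows that
$$
I_e(P_eF)\le(1+C\Delta)I_e(F)+C\Delta^{-13/3}.
$$
By Lemma 4, the other collisions of the same matching do not increase $I_e$. Summing over the pairs and averaging over the matchings gives
$$
I(F_{n+1})\le(1+C\Delta)I(F_n)+CN\Delta^{-13/3}.
$$
Since $I(F_0)=NI(f_0)$, iteration yields $I(F_n)\le CN\Delta^{-16/3}\le CN\Delta^{-6}$ for $t_n\le T$. ∎
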